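\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[Synchronization or Conjugacy to a Rotation]
{Synchronization or Conjugacy to a Rotation\\ for Random Dynamical Systems on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37H15, 37E10; Secondary: 37E45, 30C62}
\keywords{Rotation number, random circle diffeomorphisms, Lyapunov exponent, synchronization, Kotani theory}

\begin{document}

\begin{abstract}
We study the family $f_\omega+t$, where $f_\omega$ is a random $C^1$ diffeomorphism of the circle driven by an arbitrary ergodic noise. We prove that for almost every $t$ the system either synchronizes exponentially fast or is absolutely continuously conjugate to a random rotation. If the second case occurs for a set of $t$ of positive measure, then the past of the noise determines its future up to rotations. This extends Kotani theory from M\"obius maps to nonlinear maps. As applications, we obtain synchronization for almost every parameter under nondeterministic noise and under aperiodic noise with finitely many values.
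\end{abstract}

\maketitle

\section{Introduction}

In this paper, we describe the dynamics of a random circle diffeomorphism for almost every value of its rotation parameter. We assume no independence, no arithmetic condition and no closeness to a rotation.

Let $(\Omega,\mathcal F,\PP)$ be a standard Borel probability space and let $\theta$ be an invertible ergodic transformation preserving $\PP$. (A noninvertible $\theta$ can be replaced by its natural extension.) We write $\EE$ for the integral with respect to $\PP$, and $S^1=\R/\Z$. Let $f_\omega(x)$ be a measurable function on $\Omega\times\R$ such that
\begin{itemize}
\item[(1)] $f_\omega(x+1)=f_\omega(x)+1$;
\item[(2)] $f_\omega$ is $C^1$, and $K^{-1}\le f_\omega'\le K$ for a constant $K$;
\item[(3)] $\EE|f_\omega(0)|<\infty$.
\end{itemize}
We use the same letter for a circle map and its lift. For $t\in\R$, the random map $f_\omega+t$ generates a random dynamical system $\phi_t(n,\omega)$, $n\in\Z$, and a skew product
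\[
\Theta_t(\omega,x)=(\theta\omega,f_\omega(x)+t)
\]
on $\Omega\times S^1$. An \emph{invariant measure} will always mean a $\Theta_t$-invariant probability measure with marginal $\PP$. By Li and Lu \cite[Theorem A]{LL}, the rotation number
\[
\rho(t)=\lim_{n\to\infty}\frac{\phi_t(n,\omega)x}{n}
\]
exists for almost every $\omega$ and all $x$, and depends on neither. It is nondecreasing in $t$, and $\rho(t+1)=\rho(t)+1$.

We call $\phi_t$ \emph{Morse--Smale} if there are $d\ge1$, $c>0$ and two invariant random sets $A(\omega),R(\omega)\subset S^1$, each with $d$ points and alternating around the circle, such that almost surely
\[
\limsup_{n\to\infty}\frac1n\log\max_{x\in J}\partial_x\phi_t(n,\omega)x\le-c
\]
for every closed arc $J$ disjoint from $R(\omega)$, and the same holds for $\phi_t(-n,\omega)$ and arcs disjoint from $A(\omega)$. Thus every orbit starting outside the $d$ sources $R(\omega)$ approaches the orbit of one of the $d$ sinks exponentially fast.

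Our first main result is the following dichotomy.

\vskip0.1in\noindent{\bf Theorem A.} {\it Assume (1)--(3). There is a Borel set $Z=Z+1\subset\R$ with the following properties.
\begin{itemize}
\item[(i)] {\bf Synchronization:} For almost every $t\notin Z$, the system $\phi_t$ is Morse--Smale.

\item[(ii)] {\bf Conjugacy to a Random Rotation:} For every $t\in Z$, there is a unique invariant measure. It has a density $p_t$ with $p_t\in L^2(\Omega\times S^1)$ and $\log p_t\in L^1(\Omega\times S^1)$. Almost surely, $h_\omega(x)=\int_0^xp_t(\omega,y)\,dy$ is an absolutely continuous homeomorphism with absolutely continuous inverse, and
\begin{equation}\label{conj}
h_{\theta\omega}(f_\omega(x)+t)=h_\omega(x)+\beta(\omega),
\end{equation}
where $\EE\beta=\rho(t)$.

\item[(iii)] {\bf Derivative of the Rotation Number:} For every $t\in Z$,
\[
\rho'(t)=\EE\int_0^1p_t^2\,dx\ \ge\ \kappa:=\EE\left[\Big(\int_0^1\frac{2f_\omega'}{1+f_\omega'}\,dx\Big)^{-1}\right].
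\]
Hence $|Z\cap[0,1]|\le1/\kappa$. One has $\kappa>1$ unless almost every $f_\omega$ is a rotation.
\end{itemize}}
\vskip0.1in

The exceptional null set cannot be removed, since it has to contain the parameters with parabolic orbits, Denjoy counterexamples or singular conjugacies. The angle $\beta$ cannot be made constant in general, as one sees by taking the $f_\omega$ to be rotations. We make no claim about the regularity of $h_\omega$ in $\omega$ beyond measurability.

Our second main result shows that the conjugacy alternative puts a strong restriction on the noise. Let $X$ be the topological support of the law of the sequence of circle maps $(f_{\theta^n\omega})_{n\in\Z}$, in the product of the uniform topologies.

\vskip0.1in\noindent{\bf Theorem B.} {\it Assume that $Z$ has positive Lebesgue measure. Let $(f_n)$ and $(\tilde f_n)$ be two points of $X$ with $f_n=\tilde f_n$ for all $n<0$. Then there are $c_n\in S^1$, with $c_0=0$, such that
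\[
\tilde f_n(x+c_n)=f_n(x)+c_{n+1}\qquad\text{for all } n\ge0,\ x\in S^1.
\]}

Consider for instance the forced Arnold map
\begin{equation}\label{arnold}
x_{n+1}=x_n+\frac a{2\pi}\sin2\pi x_n+V_n+t,\qquad 0<a<1,
\end{equation}
where $(V_n)$ is a stationary ergodic sequence in $S^1$. By Theorem A, whatever the forcing, \eqref{arnold} is Morse--Smale for a set of $t\in[0,1]$ of measure at least $2/\sqrt{4-a^2}-1$. By Theorem B, it is Morse--Smale for almost every $t$ if $(V_n)$ is nondeterministic, or if it takes finitely many values and is not periodic.

\vskip0.1in
For a single smooth diffeomorphism, the dichotomy follows from the linearization theorem of Herman and Yoccoz \cite{Herman79,Yoccoz} and from Tsujii's theorem \cite{Tsujii} that the rotation number is rational or Diophantine for almost every $t$. Lower bounds for $\rho'$ in that setting were studied by Matsumoto \cite{Matsumoto}. For M\"obius maps, that is, for $SL(2,\R)$ cocycles, the corresponding statements form Kotani theory \cite{Kotani84,Simon,DeiftSimon,Kotani89}; see also Avila and Krikorian \cite{AK06,AK15}. That theory rests on the complex analytic properties of the Lyapunov exponent of a linear cocycle.

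For nonlinear random maps, the results known to us use special properties of the noise or of the maps. Synchronization under independent or hyperbolic noise is well understood, see \cite{Antonov,Malicet,AvilaViana}. Under quasiperiodic noise, Li and Lu \cite[Theorem B]{LL} and Krikorian, Wang, You and Zhou \cite{KWYZ} linearize systems close to rotations under arithmetic conditions. In the opposite regime, J\"ager \cite{Jager} and Rajasekar \cite{Rajasekar} construct attractors for certain strongly nonlinear families. For general ergodic noise, Gorodetski and Kleptsyn \cite{GK} proved that $\rho$ is log-H\"older continuous, and Duarte, Gorodetski and Kleptsyn \cite{DGK} expressed its increments through invariant measures. Their formula is our starting point.

The proof has two parts. In the first, we put invariant measures for different $t$ together into one measure on the $(t,x)$-plane. The increment formula bounds the mass that this measure gives to cones. We deduce that, if it is singular, it lives on Lipschitz curves, and the slope of these curves forces a nonzero Lyapunov exponent. In the second part, we make $t$ complex by gluing a chain of annuli. For a single diffeomorphism this gluing is due to V.~I.~Arnold \cite{Arnold83}, and it was developed by Risler \cite{Risler} and by Buff and Goncharuk \cite{BG}. The first part allows us to identify the boundary values of the uniformizing maps. Uniqueness theorems for holomorphic functions then give the positivity of $p_t$ and Theorem B.

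The paper is organized as follows. Section 2 contains two facts about a single random map. In Section 3, we prove a dichotomy for general monotone families, and parts (i) and (iii) of Theorem A. Part (ii) is proved in Section 4 and Theorem B in Section 5. Applications are given in Section 6.

\section{\bf Invariant Measures of Random Maps of the Circle}

In this section, the parameter is fixed and omitted. Invariant measures exist \cite[Theorem 1.5.10]{Arn98}, and their ergodic components again have marginal $\PP$. Each invariant measure $\nu$ has fiber measures $\nu_\omega$ with $(f_\omega)_*\nu_\omega=\nu_{\theta\omega}$. We extend $\nu_\omega$ periodically to $\R$ when convenient. The Lyapunov exponent of $\nu$ is $\chi(\nu)=\int\log f_\omega'(x)\,d\nu$.

Let $m$ be the product of $\PP$ and Lebesgue measure. Since $\Theta$ preserves the class of $m$, an ergodic measure is either absolutely continuous or singular with respect to $m$.

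The arguments of this section are classical; see Furstenberg \cite{Furstenberg} for the first proposition and Le Jan \cite{LeJan} for the atoms in the second.

\begin{prop}\label{unique}
If $\nu$ is an absolutely continuous ergodic invariant measure, then it is the only invariant measure. The continuous nondecreasing function $h_\omega(x)=\int_0^xd\nu_\omega$ satisfies $h_{\theta\omega}\circ f_\omega=h_\omega+\beta(\omega)$, where $\EE\beta$ is the rotation number.
\end{prop}

\begin{proof}
The equation follows from $(f_\omega)_*\nu_\omega=\nu_{\theta\omega}$. Since $|h_\omega(x)-x|\le1$, the function $\beta$ is integrable and its mean is the rotation number.

The map $H(\omega,x)=(\omega,h_\omega(x))$ sends $\nu$ to $m$. So $m$ is ergodic for $(\omega,y)\mapsto(\theta\omega,y+\beta(\omega))$. Let $\nu'$ be any invariant measure. The translates of $H_*\nu'$ in the $y$ direction are invariant and their average is $m$, so $H_*\nu'=m$. All but countably many points have only one preimage under $h_\omega$. Hence $\nu'=\nu$.
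\end{proof}

\begin{prop}\label{MS}
If $\chi(\nu)\ne0$ for every ergodic invariant measure $\nu$, then the system is Morse--Smale.
\end{prop}

\begin{proof}
Let $\nu$ be ergodic with $\chi=\chi(\nu)<0$. By dominated convergence, there is $\delta>0$ such that
\[
\EE\sup_{|x-y|\le\delta}|\log f_\omega'(x)-\log f_\omega'(y)|<|\chi|/2 .
\]
Birkhoff's theorem and induction on $n$ show that, for $\nu$-almost every $(\omega,x)$, there are a neighborhood $J$ of $x$ and a constant $C$ with
\begin{equation}\label{stable}
\max_J\partial_x\phi(n,\omega)\le Ce^{n\chi/3},\qquad n\ge0.
\end{equation}
The images of $J$ shrink and keep their positive mass. If the fiber measures had no atoms, this would contradict recurrence to a set of $\omega$ on which the $h_\omega$ are equicontinuous. So the invariant function $\nu_\omega(\{x\})$ is a positive constant, and $\nu_\omega$ is uniform on a finite set. If $\chi>0$, the same holds with time reversed.

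Fix one ergodic measure $\nu^0$ and use $(\Omega\times S^1,\nu^0,\Theta)$ as a new ergodic base, with points $\omega'=(\omega,x_0)$. Cutting the circle at $x_0$, we get a random map of $[0,1]$ that fixes both endpoints. An \emph{equilibrium} is a measurable function $e(\omega')\in[0,1]$, defined up to null sets, whose graph is invariant. It projects to an ergodic invariant measure of the original system. We call it a sink or a source according as the exponent of this measure is negative or positive. By ergodicity, two different equilibria are strictly ordered almost everywhere. By recurrence, their distance along almost every orbit does not tend to zero in either direction of time.

There are only finitely many equilibria. Otherwise, a strictly monotone sequence of them would converge to an equilibrium $e$. With positive probability some term would lie in the neighborhood of $e$ given by \eqref{stable} or by its time reversal, which is impossible.

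List the equilibria as $0=e_0<\dots<e_k=1$, and let $e_i$, $i<k$, be a sink with exponent $\chi$. Consider the supremum of those $x\in[e_i,e_{i+1}]$ for which
\[
\limsup_{n\to\infty}\frac1n\log\max_{[e_i,x]}\partial_x\phi(n,\omega)\le\chi/3 .
\]
It is an equilibrium, and it exceeds $e_i$ by \eqref{stable}. So it equals $e_{i+1}$. Then $e_{i+1}$ is not a sink, for otherwise the whole interval $[e_i,e_{i+1}]$ would shrink. The same argument applies to the left of a sink, and to sources after time reversal. Thus sinks and sources alternate, and the required estimates hold.

Finally, the sources are exactly the points with no neighborhood whose forward images have length tending to zero. The sinks are characterized similarly. So both sets depend only on $\omega$.
\end{proof}

\section{\bf Rotation Numbers of Monotone Families}

The first part of the proof does not use the additive form of the parameter, so we work with a more general family. Let $f_{t,\omega}(x)$, $t\in[0,1]$, be measurable in $\omega$ and $C^1$ in $(t,x)$. Assume (1)--(3) for each $t$, with the same $K$, and assume
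\begin{equation}\label{twist}
K^{-1}\le\partial_tf_{t,\omega}(x)\le K .
\end{equation}
We keep the notation $\Theta_t$ and $\rho(t)$.

\begin{theorem}\label{general}
For almost every $t\in[0,1]$, either the system generated by $f_{t,\omega}$ is Morse--Smale, or it has a unique invariant measure and this measure is absolutely continuous.
\end{theorem}

This covers, for example, the time-$\tau$ maps of a random differential equation $\dot x=t+v(\theta^s\omega,x)$, when $v$ is $C^1$ in $x$, both $v$ and $\partial_xv$ are bounded, and $\theta^\tau$ is ergodic.

We need two lemmas. The first is a form of the increment formula of \cite{DGK}.

\begin{lemma}\label{cross}
Let $s<t$, and let $\nu$ and $\nu'$ be invariant for $\Theta_s$ and $\Theta_t$. Then
\[
\rho(t)-\rho(s)\ge\EE\int_{S^1}\nu_\omega\big((y-K^{-1}(t-s),\,y]\big)\,\nu'_\omega(dy).
\]
For the family $f_\omega+t$,
\begin{equation}\label{exact}
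\rho(t)-\rho(s)=\EE\int_{S^1}\nu_\omega\big((y-(t-s),\,y]\big)\,\nu'_\omega(dy).
\end{equation}
\end{lemma}

\begin{proof}
Put $x_1=f_{s,\omega}(x)$ and $y_1=f_{t,\omega}(y)$. The map $(\omega,x,y)\mapsto(\theta\omega,x_1,y_1)$ preserves the measure $\nu_\omega(dx)\,\nu'_\omega(dy)\,\PP(d\omega)$. The function
\[
N=\lfloor y_1-x_1\rfloor-\lfloor y-x\rfloor
\]
is well defined on $\Omega\times S^1\times S^1$. Its Birkhoff sums telescope, so its mean is $\rho(t)-\rho(s)$. Since $\lfloor y-x\rfloor=\lfloor f_{s,\omega}(y)-x_1\rfloor$, we have
\[
N=\#\{k\in\Z:\ f_{s,\omega}(y)<x_1+k\le y_1\}.
\]
The length $y_1-f_{s,\omega}(y)$ is at least $K^{-1}(t-s)$, and it equals $t-s$ for the additive family. Both statements now follow by invariance.
\end{proof}

The second lemma turns a bound on the mass of cones into rectifiability. For related uses of cones, see Martikainen and Orponen \cite{MO}.

\begin{lemma}\label{rect}
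Let $\mathcal C=-\mathcal C$ be a nonempty open cone in $\R^2$. Let $\mu_\omega$ be a measurable family of finite measures on a bounded subset of $\R^2$, each singular with respect to area. Put
\[
E_\omega(r)=\mu_\omega\times\mu_\omega\{(p,q):\ q-p\in\mathcal C,\ |q-p|\le r\}.
\]
If $\EE E_\omega(r)\le Cr^2$ for all small $r$, then almost surely $\mu_\omega$ is carried by countably many Lipschitz curves.
\end{lemma}

\begin{proof}
After a linear change of coordinates, we may assume that $\mathcal C$ contains $\{(v,w):|w|<3|v|\}$. We use the maximum norm. A square of generation $n$ is a half-open square of the grid $4^{-n}\Z^2$, and $Q_n(q)$ is the one containing $q$. Put $e_n=16^nE_\omega(4^{-n})$. By Fatou's lemma and Fubini's theorem, almost surely
\begin{equation}\label{two}
\liminf_{j\to\infty}\sum_{i\ge0}(3/4)^{i/2}e_{j+i}^{1/2}<\infty,\qquad
\sum_{n\ge0}14^nE_\omega(4^{-n})<\infty .
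\end{equation}
Fix such an $\omega$ and omit it.

\emph{Step 1.} We claim that for $\mu$-almost every $q$,
\begin{equation}\label{heavy}
\mu(Q_n(q))\ge13^{-n}\quad\text{for all large } n.
\end{equation}
Given $\epsilon>0$, choose a compact set of area zero whose complement has mass less than $\epsilon$. Let $\mathcal Q_0$ be the family of squares of generation $j$ that meet it. Their total area $\alpha_j$ tends to zero as $j\to\infty$.

We define $\mathcal Q_{i+1}$ from $\mathcal Q_i$. Divide each $Q\in\mathcal Q_i$ into four columns according to the value of $v$. Discard the lighter of the two outer columns, call its mass $\ell(Q)$, and keep the remaining twelve subsquares. If $p$ and $q$ lie in different outer columns of $Q$, then $q-p\in\mathcal C$. Therefore
\[
\sum_{Q\in\mathcal Q_i}\ell(Q)^2\le E(4^{-j-i})=16^{-j-i}e_{j+i}.
\]
The family $\mathcal Q_i$ has $12^i16^j\alpha_j$ members. By the Cauchy--Schwarz inequality, the total discarded mass is at most
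\[
\alpha_j^{1/2}\sum_{i\ge0}(3/4)^{i/2}e_{j+i}^{1/2}.
\]
By \eqref{two}, this is less than $\epsilon$ for a suitable $j$. So, apart from mass $2\epsilon$, the measure $\mu$ is carried by a set that meets $O(12^n)$ squares of generation $n$. Those among these squares with mass below $13^{-n}$ have total mass $O((12/13)^n)$. The Borel--Cantelli lemma and the arbitrariness of $\epsilon$ give \eqref{heavy}.

\emph{Step 2.} By the second part of \eqref{two}, for $\mu$-almost every $p$,
\begin{equation}\label{light}
\mu\big((p+\mathcal C)\cap B(p,4^{-n})\big)\le14^{-n}\quad\text{for all large } n.
\end{equation}
Let $Y_N$ be the set of points at which both \eqref{heavy} and \eqref{light} hold for all $n\ge N$. Suppose that $p,q\in Y_N$ are distinct and very close, and that $q-p=(v,w)$ with $|w|\le|v|$. Choose $n$ with $4^{-n-2}\le|v|<4^{-n-1}$. Then $Q_{n+3}(q)$ is contained in $(p+\mathcal C)\cap B(p,4^{-n})$. Hence $13^{-n-3}\le14^{-n}$, which is false for large $n$. Thus $Y_N$ is locally contained in the graph of a Lipschitz function $v=\gamma(w)$. The sets $Y_N$ carry $\mu$, and the lemma follows.
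\end{proof}

\noindent{\bf Proof of Theorem \ref{general}.}
Let $B$ be the set of $t$ for which there is a singular ergodic invariant measure with zero exponent. By Propositions \ref{unique} and \ref{MS}, it suffices to show that $|B|=0$.

The pairs $(t,\nu)$ with these properties form a Borel set. Indeed, $\chi$ is a Borel function, and the other conditions can be tested on a countable generating algebra, ergodicity by means of the mean ergodic theorem. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris}, $B$ is Lebesgue measurable and admits a measurable selection. Suppose that $|B|>0$. After removing a null set, we have a Borel family $\nu_t$, $t\in B$, of such measures. Define a measure on the $(t,x)$-plane by
\[
\mu_\omega(dt,dx)=\mathbf 1_B(t)\,dt\,\nu_{t,\omega}(dx).
\]
Almost surely it is singular with respect to area.

Restrict $\mu_\omega$ to $0\le x<1$, and let $\mathcal C=\{(t,x):0<x/t<K^{-1}\}$. By Lemma \ref{cross},
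\[
\EE E_\omega(r)\le2\int_0^r\!\int_0^{1-\delta}\big(\rho(s+\delta)-\rho(s)\big)\,ds\,d\delta\le(\rho(1)-\rho(0))\,r^2 .
\]
By Lemma \ref{rect}, $\mu_\omega$ is almost surely carried by countably many Lipschitz curves.

A set whose projection to the $t$-axis is null has $\mu_\omega$-measure zero. In particular, $\mu_\omega$ is absolutely continuous with respect to length on these curves. Such a measure has an approximate tangent line at almost every point $p$: the measures $r^{-1}\mu_\omega(p+r\,\cdot\,)$ converge, as $r\to0$, to a positive multiple of length on a line \cite[Theorem 2.83]{AFP}. By the area formula, the points of a Lipschitz curve at which the tangent is parallel to the $x$-axis project to a null set of $t$. So the tangent line has the form $\R\cdot(1,u)$ at $\mu_\omega$-almost every point. The slope $u(t,\omega,x)$ is jointly measurable, since it is a limit of ratios of second moments of $\mu_\omega$ on small balls.

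The $C^1$ diffeomorphism $(t,x)\mapsto(t,f_{t,\omega}(x))$ sends $\mu_\omega$ to $\mu_{\theta\omega}$, so it sends tangent lines to tangent lines. By Fubini's theorem, for almost every $t\in B$,
\begin{equation}\label{slope}
u\circ\Theta_t=u\,\partial_xf+\partial_tf\qquad\nu_t\text{-almost everywhere.}
\end{equation}
Fix such a $t$. The set $\{u\ge0\}$ is mapped into $\{u>0\}$. By invariance and ergodicity, either $u>0$ almost everywhere or $u<0$ almost everywhere.

In the first case, $\log u\circ\Theta_t-\log u\ge\log\partial_xf+g$ for a bounded function $g>0$. Since $\chi(\nu_t)=0$, Birkhoff's theorem gives $u\circ\Theta_t^n\to\infty$. In the second case, $\log|u|\circ\Theta_t-\log|u|\le\log\partial_xf-g$ for such a $g$, and $u\circ\Theta_t^n\to0$. Both conclusions contradict Poincar\'e recurrence. The proof is complete.
\hfill$\square$

\vskip0.1in
From now on we consider the family $f_\omega+t$. Let $Z$ be the set of $t$ for which there is an absolutely continuous ergodic invariant measure. Theorem \ref{general} gives part (i) of Theorem A. We shall remove null sets from $Z$, periodically, without changing its name. By the selection argument above, we may assume that $Z$ is Borel and that the densities $p_t$ are jointly measurable.

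For $t\in Z$, put
\[
a_t(\omega,\sigma,x)=p_t(\omega,x+\sigma t),\qquad(\omega,\sigma,x)\in\Omega\times[0,1]\times S^1 .
\]
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm in $L^2(\Omega\times[0,1]\times S^1)$.

\begin{prop}\label{L2}
For almost every $t\in Z$, we have $\rho'(t)=\|a_t\|^2=\EE\int_0^1p_t^2\,dx\ge\kappa$.
\end{prop}

\begin{proof}
For distinct $s,t\in Z$, formula \eqref{exact} reads
\[
\frac{\rho(t)-\rho(s)}{t-s}=\int a_sa_t .
\]
The function $\rho$ is differentiable almost everywhere. Apply Lusin's theorem to the map $t\mapsto a_t\in L^1$. For almost every $t\in Z$, it provides $s_j\in Z\setminus\{t\}$ with $s_j\to t$ and $a_{s_j}\to a_t$ almost everywhere. Fatou's lemma gives $\|a_t\|^2\le\rho'(t)<\infty$. Applying Lusin's theorem again, now in $L^2$, we obtain equality.

By invariance, $p_t(\theta\omega,f_\omega(x)+t)f_\omega'(x)=p_t(\omega,x)$. Therefore
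\[
\EE\int_0^1p_t^2\,dx=\EE\int_0^1p_t^2\,\frac{1+f_\omega'}{2f_\omega'}\,dx\ge\kappa,
\]
by the Cauchy--Schwarz inequality and $\int_0^1p_t\,dx=1$.
\end{proof}

We remove from $Z$ the exceptional set of this proposition. Since $\int_0^1\rho'\le1$, we get $|Z\cap[0,1]|\le1/\kappa$. The function $2y/(1+y)$ is strictly concave, so $\kappa>1$ unless $f'_\omega\equiv1$ almost surely. This proves part (iii) of Theorem A.

\section{\bf Conjugacy to a Random Rotation}

So far, $h_\omega$ is only a semiconjugacy. In this section, we show that it is a conjugacy by solving \eqref{conj} for complex parameters. The densities $p_t$ do not depend on the choice of lifts, so we assume that $f_\omega(0)\in[0,1)$.

Let $\HH$ be the upper half-plane. We shall use two classical theorems on a holomorphic function $F$ in $\HH$, see \cite[Chapter 6]{Pommerenke}.
\begin{itemize}
\item \emph{Plessner's theorem.} At almost every $t\in\R$, either $F$ has a finite nontangential limit, or $F$ maps every truncated Stolz angle at $t$ onto a dense subset of $\C$.
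\item \emph{The Luzin--Privalov theorem.} If $F$ has nontangential limit zero on a set of positive measure, then $F\equiv0$.
\end{itemize}

Let $\mathbf f=(f_n)_{n\in\Z}$ be a sequence of increasing $K$-bi-Lipschitz maps of $\R$ with $f_n(x+1)=f_n(x)+1$ and $|f_n(0)|\le2$. For $z\in\HH$, let $S_z=\{0\le\im w\le\im z\}$. Divide the plane into the strips
\[
T_n=\{y+i(\sigma-n):\ y\in\R,\ 0\le\sigma\le1\},
\]
and define bi-Lipschitz charts $\zeta_n:T_n\to S_z$ by
\begin{equation}\label{chart}
\zeta_n\big(y+i(\sigma-n)\big)=(1-\sigma)y+\sigma f_{n-1}(y)+\sigma z .
\end{equation}
The Beltrami coefficient of $\zeta_n$ is
\[
\frac{1+i\tau}{1-i\tau},\qquad\text{where }\ \tau=\frac{z+f_{n-1}(y)-y}{1-\sigma+\sigma f_{n-1}'(y)} .
\]
These coefficients define a Beltrami coefficient on $\C$. It is $1$-periodic and holomorphic in $z$. Its modulus is bounded away from $1$, uniformly in $\mathbf f$ and locally uniformly in $z$.

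By the measurable Riemann mapping theorem \cite{AB}, there is a unique quasiconformal homeomorphism $W^z$ of $\C$ with this coefficient that fixes $0$ and $1$, and $W^z(w)$ is holomorphic in $z$. It conjugates $w\mapsto w+1$ to a complex affine map without fixed points, so $W^z(w+1)=W^z(w)+1$. The maps
\[
\Psi_n^z=W^z\circ\zeta_n^{-1}:S_z\to\C
\]
are continuous and injective, and holomorphic in the interior of $S_z$. They satisfy $\Psi_0^z(0)=0$ and
\begin{equation}\label{glue}
\Psi_{n+1}^z(f_n(x)+z)=\Psi_n^z(x),\qquad x\in\R .
\end{equation}

\begin{lemma}\label{chain}
\begin{itemize}
\item[(a)] For fixed $\sigma\in[0,1]$ and $x\in\R$, the function $\Psi_n^z(x+\sigma z)$ is holomorphic in $z$.
\item[(b)] The map $W^z$ depends continuously on $(z,\mathbf f)$, for locally uniform convergence and the product topology on sequences.
\item[(c)] Up to additive constants, shifting $\mathbf f$ shifts the sequence $(\Psi_n^z)$. Replacing $f_n$ by $f_n(\cdot+c_n)-c_{n+1}$, with $c_n\in\R$, replaces $\Psi^z_n$ by $\Psi^z_n(\cdot+c_n)$, again up to additive constants. In particular, the choice of lifts affects only the constants.
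\end{itemize}
\end{lemma}

\begin{proof}
The point $\zeta_n^{-1}(x+\sigma z)$ does not depend on $z$, which gives (a). For (b), the normalized maps $W^z$ form a compact family when $z$ stays in a compact set. The charts converge, and limits of holomorphic maps are holomorphic. So every limit has the right Beltrami coefficient, and uniqueness applies. In (c), the proposed maps satisfy \eqref{glue} for the new sequence. They therefore assemble into a quasiconformal homeomorphism that has the new Beltrami coefficient and commutes with $w\mapsto w+1$. Such a map is unique up to an additive constant.
\end{proof}

For $\mathbf f=(f_{\theta^n\omega})$, write $\Psi_\omega^z$ for $\Psi_0^z$, and set
\[
a_z(\omega,\sigma,x)=(\Psi_\omega^z)'(x+\sigma z),\qquad0<\sigma<1 .
\]
This is holomorphic in $z$, by Lemma \ref{chain}(a) and Cauchy's estimates. The integral of $|a_z|^2$ over $(\sigma,x)$ is the area of the image of one period of $S_z$, divided by $\im z$. By compactness it is bounded in $\omega$, so $\|a_z\|<\infty$.

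\begin{prop}\label{limit}
For every $t\in Z$, we have $\|a_z-a_t\|\to0$ as $z\to t$ nontangentially.
\end{prop}

\begin{proof}
We use an energy identity of the kind familiar in random homogenization \cite{GP}. Let $h_\omega$ be the semiconjugacy at the parameter $t$, and put
\[
D_\omega(\sigma,x)=\Psi_\omega^z(x+\sigma z)-h_\omega(x+\sigma t).
\]
This function belongs to $W^{1,2}([0,1]\times S^1)$, and
\[
\partial_xD=a_z-a_t,\qquad\partial_\sigma D=za_z-ta_t .
\]
By \eqref{conj} and \eqref{glue},
\begin{equation}\label{trace}
D_{\theta\omega}(1,f_\omega(x))=D_\omega(0,x)+\text{const}(\omega).
\end{equation}

The quadratic form $Q(g)=\im\int_{S^1}g\,d\bar g$ is continuous on $H^{1/2}(S^1)$ modulo constants. It is invariant under orientation preserving $C^1$ changes of variable. Integration by parts and the trace theorem give
\[
2\im\int_0^1\!\!\int_{S^1}\partial_\sigma D\,\overline{\partial_xD}\,dx\,d\sigma=Q(D(1,\cdot))-Q(D(0,\cdot)),
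\]
and both terms on the right are integrable in $\omega$. Their expectations agree, by \eqref{trace} and the invariance of $\PP$. Thus $\im\langle za_z-ta_t,a_z-a_t\rangle=0$, and so
\begin{equation}\label{energy}
\|a_z-a_t\|^2\le\frac{|z-t|}{\im z}\,|\langle a_t,a_z-a_t\rangle| .
\end{equation}

In particular, $a_z$ is bounded in each Stolz angle. Let $D^*$ be a weak limit point of $D$ in $L^2(\Omega;W^{1,2}/\C)$, as $z\to t$ in such an angle. Since $\partial_\sigma D-t\,\partial_xD=(z-t)a_z\to0$, we have $D^*_\omega=g_\omega(x+\sigma t)$ with $g_\omega\in W^{1,2}(S^1)$. The linear relation \eqref{trace} passes to the limit and gives
\[
g_{\theta\omega}(f_\omega(x)+t)=g_\omega(x)+\text{const}(\omega).
\]
So $g'_\omega(x)\,dm$ is a $\Theta_t$-invariant complex measure. The positive and negative parts of its real and imaginary parts are invariant too, and their marginals are multiples of $\PP$. By Proposition \ref{unique}, $g'$ is a constant multiple of $p_t$. Its integral is zero, so $g'=0$.

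Hence $a_z\to a_t$ weakly. By \eqref{energy}, the convergence is strong.
\end{proof}

\noindent{\bf Proof of Theorem A(ii).}
Let $\lambda$ be the normalized restriction of the product measure to $\Omega\times[\frac13,\frac23]\times S^1$. The maps $\Psi_\omega^z$ are univalent and belong to a compact family. So $|a_z|$ is bounded above and away from zero on this set, locally uniformly in $z$. Therefore
\[
U(z)=\int\log|a_z|\,d\lambda
\]
is harmonic in $\HH$. By Proposition \ref{limit} and Jensen's inequality, $U$ is bounded above near each $t\in Z$ in every Stolz angle. Apply Plessner's theorem to a holomorphic function with real part $U$. It shows that $U$ has a finite nontangential limit $U^*(t)$ at almost every $t\in Z$.

For such $t$ and every $\eta>0$,
\[
\int\log(a_t+\eta)\,d\lambda=\lim_{\epsilon\to0}\int\log(|a_{t+i\epsilon}|+\eta)\,d\lambda\ge U^*(t).
\]
Letting $\eta\to0$, we obtain $\log p_t\in L^1$. We remove the remaining null set from $Z$. Now $h_\omega$ is absolutely continuous and its derivative is positive almost everywhere. So it is a homeomorphism, and its inverse is absolutely continuous. The other assertions follow from Propositions \ref{unique} and \ref{L2}.
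\hfill$\square$

\vskip0.1in
For Theorem B, we also need convergence on the boundary of the strip.

\begin{lemma}\label{uniform}
For every $t\in Z$, $\ \sup_{x\in\R}|\Psi_\omega^{t+i\epsilon}(x)-h_\omega(x)|\to0$ in probability as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Use \eqref{chart} with $z=t$. Define a real function $W^t$ by $h_\omega\circ\zeta_0$ on $T_0$ and by $h_{\theta\omega}\circ\zeta_1-\beta(\omega)$ on $T_1$. By \eqref{conj}, it is continuous on $T_0\cup T_1$. By Proposition \ref{limit}, the gradient of $W^{t+i\epsilon}-W^t$ tends to zero in $L^2(\Omega\times(T_0\cup T_1)/\Z)$.

Every sequence $\epsilon\to0$ has a subsequence along which the squares of these norms are summable. Along it, for almost every $\omega$, the oscillation of $W^{t+i\epsilon}-W^t$ tends to zero on almost every horizontal line and almost every vertical segment of $T_0\cup T_1$.

Given $\eta>0$, form from such lines a periodic rectangular grid whose cells cover $\R$, so fine that $W^t$ oscillates by less than $\eta$ on each cell. The oscillation of $W^{t+i\epsilon}-W^t$ on the grid tends to zero. The map $W^{t+i\epsilon}$ is open, so its real and imaginary parts attain their extreme values over a cell on the boundary of the cell. Hence the oscillation of $W^{t+i\epsilon}-W^t$ on $\R$ is eventually at most $10\eta$. Both functions vanish at $0$, and the lemma follows.
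\end{proof}

\section{\bf Determinism of the Noise}

In this section, we prove Theorem B. The main point is to pass from almost every sequence to every sequence in $X$. In the linear theory, this is done by using bounded harmonic functions to show that the reflectionless property is closed \cite{Kotani89,Remling}. We obtain such functions from the universal cover of $\C\setminus\Z$.

The interval $(0,1)$ is a geodesic of the hyperbolic metric of $\C\setminus\Z$, by symmetry. Choose a holomorphic universal covering $\Pi:\HH\to\C\setminus\Z$ with $\Pi(i\R_+)=(0,1)$.

Let $\mathcal E$ be the space of continuous injective maps $\gamma:\R\to\C$ with $\gamma(x+1)=\gamma(x)+1$, in the uniform topology. Let $\mathcal E_0$ be the path component of the identity. It contains all the real $\gamma\in\mathcal E$, by linear interpolation. It contains the curves $\Psi_0^z|_\R$, as one sees by scaling the Beltrami coefficient to zero. Put $\Delta=\{(x,x'):0<x-x'<1\}$. For $\gamma\in\mathcal E$ and $(x,x')\in\Delta$, we have $\gamma(x)-\gamma(x')\notin\Z$.

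\begin{lemma}\label{lift}
There is a continuous map $L:\mathcal E_0\times\Delta\to\HH$ such that
\[
\Pi\big(L(\gamma,x,x')\big)=\gamma(x)-\gamma(x'),
\]
and $L(\gamma,x,x')\in i\R_+$ whenever $\gamma$ is real.
\end{lemma}

\begin{proof}
Since $\Delta$ is simply connected, for each $\gamma$ the map $\gamma(x)-\gamma(x')$ has a lift $\ell:\Delta\to\HH$, unique up to a deck transformation. As $x\downarrow0$, the point $\ell(x,0)$ eventually stays in one component of $\Pi^{-1}\{0<|w|<\frac12\}$. As $x\uparrow1$, it eventually stays in one component of $\Pi^{-1}\{0<|w-1|<\frac12\}$. We call these two components the \emph{ends} of $\ell$.

Suppose that $\gamma_j\to\gamma$, and that lifts $\ell_j$ converge to $\ell$ at one point. Then they converge locally uniformly on $\Delta$. There is $x_0>0$ such that $0<|\gamma_j(x)-\gamma_j(0)|<\frac12$ for $0<x\le x_0$ and all large $j$, and similarly near $x=1$. So $\ell_j$ and $\ell$ have the same ends for large $j$.

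Let $V_0,V_1$ be the ends of the lift of $x-x'$ with values in $i\R_+$. Lifting along a path from the identity, we see that every $\gamma\in\mathcal E_0$ has a lift with these ends. It is unique. Indeed, a deck transformation preserving both $V_0$ and $V_1$ is represented by a power of a loop around $0$ and also by a power of a loop around $1$, so it is trivial. We take this lift as $L$. It is continuous by the preceding paragraph. For real $\gamma$, the lift with values in $i\R_+$ has ends $V_0,V_1$.
\end{proof}

Let $\varpi(z)$ be the harmonic measure of $\R\setminus Z$ at $z\in\HH$. It has nontangential limit zero at almost every point of $Z$.

\begin{prop}\label{flat}
There are absolute constants $C,\eta_0>0$ such that every $\mathbf f\in X$ has the following property. Whenever $\varpi(z)\le\eta_0$, $n\in\Z$ and $x'\le x\le x'+1$,
\begin{equation}\label{refl}
\dist\big(\Psi_n^z(x)-\Psi_n^z(x'),[0,1]\big)\le C\varpi(z).
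\end{equation}
\end{prop}

\begin{proof}
Fix $(x,x')\in\Delta$. For each $\mathbf f$, the function $z\mapsto L(\Psi_0^z|_\R,x,x')$ is a continuous lift of a holomorphic function. So
\[
v_{\mathbf f}(z)=\arg L(\Psi_0^z|_\R,x,x')-\frac\pi2
\]
is harmonic, and $|v_{\mathbf f}|<\pi/2$. For $t\in Z$, the homeomorphism $h_\omega$ is a real element of $\mathcal E_0$. By Lemmas \ref{uniform} and \ref{lift}, $v_{\mathbf f}(t+i\epsilon)\to0$ in probability. By the theorems of Fatou and Fubini, for almost every $\mathbf f$ the boundary function of $v_{\mathbf f}$ vanishes almost everywhere on $Z$. The Poisson formula then gives
\[
|v_{\mathbf f}(z)|\le\frac\pi2\,\varpi(z),\qquad z\in\HH .
\]
By Lemmas \ref{chain} and \ref{lift}, this is a closed condition on $\mathbf f$. So it holds for every $\mathbf f\in X$.

When $\varpi(z)$ is small, the inequality puts $\Psi_0^z(x)-\Psi_0^z(x')$ within hyperbolic distance $O(\varpi(z))$ of $(0,1)$. On bounded sets, the hyperbolic metric of $\C\setminus\Z$ is at least a constant multiple of the Euclidean metric. This proves \eqref{refl} for $n=0$. The general case follows from the shift invariance of $X$.
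\end{proof}

\begin{prop}\label{onestep}
Assume that $|Z|>0$. Let $\mathbf f$ and $\tilde{\mathbf f}$ be two sequences as in Section 4 that have the property in Proposition \ref{flat}. If $f_n=\tilde f_n$ for all $n<0$, then $\tilde f_0-f_0$ is constant.
\end{prop}

\begin{proof}
\emph{Step 1.} We show that $\Psi_0^z=\tilde\Psi_0^z$ on $\R$ for all $z\in\HH$.

Write $\gamma=\Psi_0^z|_\R$. It defines a Jordan curve in the cylinder $\C/\Z$. For $0\le x\le1$, let $\eta_z(x)$ be the harmonic measure of $\gamma([0,x])$ in the domain above this curve, seen from the upper end of the cylinder. The Beltrami coefficients of $W^z$ and $\tilde W^z$ in the upper half-plane involve only the maps with negative indices. So $\tilde W^z\circ(W^z)^{-1}$ is conformal above $\gamma$, and $\eta_z=\tilde\eta_z$.

We claim that $\gamma(x)-\eta_z(x)\to0$ as $\varpi(z)\to0$. Put $\delta=C\varpi(z)$. By \eqref{refl} and $\gamma(0)=0$, the curve lies in $|\im w|\le\delta$. Moreover,
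\[
\re\gamma([0,x])\subset[-\delta,\re\gamma(x)+\delta],\qquad
\re\gamma([x,1])\subset[\re\gamma(x)-\delta,1+\delta].
\]
Brownian motion coming from the upper end first meets the circle $\im w=2\delta$ at a uniformly distributed point. It then hits $\gamma$ before it reaches $\im w=-2\delta$. Its horizontal displacement in the meantime tends to zero in probability as $\delta\to0$. Hence
\[
\eta_z(x)\le\re\gamma(x)+o(1),\qquad1-\eta_z(x)\le1-\re\gamma(x)+o(1),
\]
which proves the claim.

The claim applies to $\tilde{\mathbf f}$ as well. So the holomorphic function $z\mapsto\Psi_0^z(x)-\tilde\Psi_0^z(x)$ has nontangential limit zero almost everywhere on $Z$. It vanishes identically, by the Luzin--Privalov theorem.

\emph{Step 2.} We recover $f_0$ by letting $z=iy$ with $y\to\infty$. Put $F(w)=f_0(\re w)+i\im w$, and
\[
P_y(w)=\begin{cases}\Psi_0^{iy}(w),&0\le\im w\le y,\\ \Psi_1^{iy}(F(w)+iy),&-y\le\im w\le0.\end{cases}
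\]
By \eqref{glue}, this is a $K$-quasiconformal embedding of the strip $|\im w|<y$ into $\C$. It fixes $0$ and commutes with $w\mapsto w+1$. Along a sequence $y\to\infty$, the maps $P_y$ and $\tilde P_y$ converge locally uniformly to quasiconformal homeomorphisms $P$ and $\tilde P$ of $\C$. By Step 1, $P=\tilde P$ on $\R$.

The maps $G=P\circ F^{-1}$ and $\tilde G=\tilde P\circ\tilde F^{-1}$ are conformal in the lower half-plane, and they send it onto the same domain. So $\tilde G^{-1}\circ G$ is an automorphism of the lower half-plane that commutes with $w\mapsto w+1$. It is therefore a real translation. On $\R$ it equals $\tilde f_0\circ f_0^{-1}$, and the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem B.}
By Propositions \ref{flat} and \ref{onestep}, $\tilde f_0=f_0+c_1$ for some $c_1$. In the sequence $\tilde{\mathbf f}$, replace $\tilde f_0$ by $\tilde f_0-c_1$ and $\tilde f_1$ by $\tilde f_1(\cdot+c_1)$. By Lemma \ref{chain}(c), the new sequence still satisfies \eqref{refl}. It agrees with $\mathbf f$ for $n\le0$. Applying Proposition \ref{onestep} to the shifted sequences, we get $\tilde f_1(\cdot+c_1)=f_1+c_2$ for some $c_2$. The theorem follows by induction.
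\hfill$\square$

\section{\bf Applications}

In this section, we apply Theorems A and B to four classes of systems.

\vskip0.1in
\noindent{\bf Example 1.} Let $\Omega$ be a point, and let $f$ be any orientation preserving $C^1$ diffeomorphism of the circle. For almost every $t$, either $f+t$ is Morse--Smale, or it is conjugate to an irrational rotation by a homeomorphism that is absolutely continuous together with its inverse. Thus the conclusion of Denjoy's theorem, which fails in class $C^1$, holds for almost every parameter in every such family.

\vskip0.1in
\noindent{\bf Example 2.} Let $f_\omega=g+V(\omega)$, where $g$ is a $C^1$ diffeomorphism whose derivative has least period $1$, and $V:\Omega\to S^1$ is measurable. Put $V_n=V\circ\theta^n$.

\begin{theorem}\label{additive}
The system $x_{n+1}=g(x_n)+V_n+t$ is Morse--Smale for almost every $t$ in each of the following cases:
\begin{itemize}
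\item[(i)] $V_0$ is not almost surely equal to a measurable function of $(V_n)_{n<0}$;
\item[(ii)] $V$ takes finitely many values, and $(V_n)$ is not almost surely periodic;
\item[(iii)] $\theta$ is an irrational rotation of $\Omega=S^1$, and $V$ is continuous except at one point, where it has two different one-sided limits in $S^1$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $|Z|>0$, and let $Y\subset(S^1)^\Z$ be the support of the law of $(V_n)$. In Theorem B, differentiation gives $g'(\cdot+c_n)=g'$, so every $c_n$ is zero. Hence the negative coordinates of a point of $Y$ determine its zeroth coordinate. Since $Y$ is compact, they determine it continuously. This excludes (i).

In case (ii), the zeroth coordinate is then a function of finitely many preceding ones. So the sequences in $Y$ are eventually periodic, with bounded period and bounded preperiod. By shift invariance they are periodic, which is a contradiction.

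In case (iii), approaching the discontinuity from the two sides gives two points of $Y$ that differ only at $n=0$. This is again a contradiction.
\end{proof}

For Schr\"odinger cocycles, the three cases correspond to results of \cite{Kotani84,Simon}, \cite{Kotani89} and \cite{DK}. For the map \eqref{arnold} and an arbitrary $V$, we have
\[
\frac1\kappa=\int_0^1\frac{2(1+a\cos2\pi x)}{2+a\cos2\pi x}\,dx=2-\frac2{\sqrt{4-a^2}},
\]
which gives the bound stated in the introduction.

\vskip0.1in
\noindent{\bf Example 3.} Let $g_1,\dots,g_k$ be orientation preserving $C^1$ diffeomorphisms of the circle such that no $g_i'$ is a translate of $g_j'$ for $i\ne j$. Let $(\omega_n)$ be a stationary ergodic sequence in $\{1,\dots,k\}$ that is not almost surely periodic. Then the random composition of the maps $g_{\omega_n}+t$ is Morse--Smale for almost every $t$. Indeed, if $|Z|>0$, Theorem B shows that the past symbols determine the present one, and we conclude as in Theorem \ref{additive}(ii). The sequence may have zero entropy; the Fibonacci and Thue--Morse sequences are examples.

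\vskip0.1in
\noindent{\bf Example 4.} Let $\alpha$ be any irrational number, and let $g$ be any orientation preserving $C^1$ diffeomorphism of the circle other than a rotation. Consider the torus map
\[
\Theta(\omega,x)=(\omega+\alpha,\ g(x)+\omega).
\]
For M\"obius $g$, this is an example of Herman \cite{Herman83}. Nonlinear maps of this kind were proposed by Hunt and Ott \cite{HO} as models of robust strange nonchaotic attractors.

Adding $t$ to $g$ amounts to translating $\omega$, so all the maps $\Theta_t$ are isomorphic. Since $\kappa>1$, Theorem A shows that $\Theta$ itself is Morse--Smale in the sense of Section 1.

Its set of sinks $A(\omega)$ does not agree almost everywhere with a continuous family of $d$-point sets. If it did, the sum of the $d$ points would be a circle map of some degree $k$, and invariance would give $k=k+d$. Thus $\Theta$ has a strange nonchaotic attractor for every such $\alpha$ and $g$.

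\end{document}
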